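\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bR}{\mathbf R}
\newcommand{\bM}{\mathbf M}
\newcommand{\bG}{\mathbf G}
\newcommand{\bN}{\mathbf N}
\newcommand{\bX}{\mathbf X}
\newcommand{\bT}{\mathbf T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sH}{\mathsf H}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\spc}{\mathrm{sp}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\title[Bilinear sums of Frobenius characters]{Bilinear sums of Frobenius characters and symplectic variances over a fixed finite field}
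\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kuperberg and Lal\'in proved that, as $q\to\infty$, the Frobenius classes of the curves $y^2=D(x)$ equidistribute when $D$ has a prescribed factorization type, and they deduced symplectic formulas for variances of divisor sums. We keep $q$ fixed and let the genus grow. Our main result is a power saving in bilinear sums, with arbitrary coefficients, of irreducible characters of the Frobenius class of $y^2=A(x)B(x)$. For large $q$ it gives cancellation uniformly over all factorization types. It also gives a single field over which the variance of $d_k$ over quadratic residues has the symplectic asymptotic for every $k$, beyond the range reached by the Riemann hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the distribution of the Frobenius classes of hyperelliptic curves over a fixed finite field, and the variances of divisor sums that it governs. We prove a bilinear estimate and use it twice: on the factorization of the conductor and, after quadratic reciprocity, on the factorization of the polynomial being summed.

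Let $q$ be an odd prime power. Write $\mathcal M_n$ and $\cP_n$ for the monic and the monic irreducible polynomials of degree $n$ in $\F_q[T]$. For a partition $\sigma$ of $n$, let $\cP_\sigma$ be the set of square-free $D\in\mathcal M_n$ whose prime factors have the parts of $\sigma$ as their degrees, and let $\langle\cdot\rangle_\sigma$ be the average over $\cP_\sigma$. A square-free $D\in\mathcal M_n$ has a quadratic character $\chi_D=\left(\frac D\cdot\right)$ and a unitarized Frobenius class $\Theta_D\in\Sp(2g)$, where $g=\lfloor (n-1)/2\rfloor$. With $d_k$ the $k$-fold divisor function, put
\[
M(m;d_k\chi_D)=\sum_{f\in\mathcal M_m}d_k(f)\chi_D(f),\qquad
I_k(m;g)=\int_{\Sp(2g)}\bigl([x^m]\det(1+xU)^k\bigr)^2\,dU .
\]
For prime $P$, the sum of $d_k$ over the quadratic residues modulo $P$ in $\mathcal M_m$ differs from its main term by $\frac12M(m;d_k\chi_P)$.

Building on an argument of Katz, Kuperberg and Lal\'in \cite[Theorem 3.2]{KL1} showed that for fixed $n=2g+1$ and $\sigma$, the classes $\Theta_D$ with $D\in\cP_\sigma$ equidistribute as $q\to\infty$. They deduced that the mean square of $M(m;d_k\chi_P)$ over $\cP_n$ is asymptotic to $q^mI_k(m;g)$, a symplectic counterpart of \cite{KR3}. In \cite{KL2} they made the corresponding conjecture over the integers. The faithful analogue of that conjecture has $q$ fixed, $g\to\infty$ and $m/2g\to c\in(0,k)$.

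In this regime the Riemann hypothesis handles $c<\frac12$, where only diagonal terms contribute. The value $\frac12$ is the first transition point of the matrix integral \cite{KL2}. It corresponds to the second moment of $L(\frac12,\chi_P)$, treated by Andrade and Keating \cite{AK} and by Bui and Florea \cite{BF}. Higher moments are conjectured in \cite{AJS}.

For the family of all square-free $D$, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} obtained the $k$th moment for $q$ large in terms of $k$ by homological stability. Wang \cite{Wa} treated ratios. Ellenberg and Shusterman \cite{ES} and Ma \cite{Ma} proved homological vanishing theorems for braided vector spaces, with applications to particular arithmetic functions of the conductor and to character sums. In all these arguments the rank of the local system must be at most a small power of $q^n$. This excludes factorization types with many parts, and it forces $q$ to grow with $k$. Arbitrary coefficients allow us to remove the first restriction and, in a certain range, the second.

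For a partition $\lambda$ of length $\ell(\lambda)\le g$, let $\spc_\lambda$ be the corresponding irreducible character of $\Sp(2g)$. We say that $\lambda$ has \emph{rank at most $r$} if $\lambda_{r+1}\le r$. We set $\spc_\lambda(\Theta_D)=0$ if $D$ is not square-free.

\begin{thm}\label{thm:bilinear}
For each $r\ge1$ there are $\theta,C>0$ with the following property. Let $q$ be odd, let $a,b\ge1$ and $n=a+b$, and let $\lambda$ have rank at most $r$. Then for all complex numbers $\alpha_A,\beta_B$,
\[
\Bigl|\sum_{A\in\mathcal M_a}\sum_{B\in\mathcal M_b}\alpha_A\beta_B\,\spc_\lambda(\Theta_{AB})\Bigr|
\le C^{\,n+|\lambda|}\,q^{\frac{n+1}2-\theta\min(a,b,|\lambda|)}\,\|\alpha\|_2\|\beta\|_2 .
\]
\end{thm}

This saves a power of $q^n$ when $q$ is large and $a,b,|\lambda|\asymp n$. Characters with $|\lambda|$ small compared to $n$ are short Dirichlet polynomials, and they account for the arithmetic factors. The first application is a fixed-field version of the equidistribution theorem of \cite{KL1}.

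\begin{thm}\label{thm:types}
For each $r\ge1$ there are $q_0$ and $\delta>0$ such that the following holds for odd $q\ge q_0$. If $n$ is odd, $\lambda$ has rank at most $r$, and $n/r\le|\lambda|\le rn$, then for every partition $\sigma$ of $n$,
\[
\sum_{D\in\cP_\sigma}\spc_\lambda(\Theta_D)\ll_{q,r}q^{(1-\delta)n}.
\]
\end{thm}

Define
\[
a_k=\prod_P\Bigl(1-\frac1{|P|}\Bigr)^{\frac{k(k+1)}2}\,\frac{(1-|P|^{-1/2})^{-k}+(1+|P|^{-1/2})^{-k}}2 .
\]

\begin{cor}\label{cor:var}
For each $k\ge1$ there are $q_0$ and $C_1$ such that the following holds for odd $q\ge q_0$. Let $n=2g+1\to\infty$ and $m/2g\to c\in(0,k)$. Uniformly over the partitions $\sigma$ of $n$ whose parts are all at least $C_1\log_qn$,
\[
\bigl\langle M(m;d_k\chi_D)^2\bigr\rangle_\sigma\sim a_{2k}\,q^mI_k(m;g),\qquad
\bigl\langle L(\tfrac12,\chi_D)^k\bigr\rangle_\sigma\sim a_k\int_{\Sp(2g)}\det(1-U)^k\,dU .
\]
\end{cor}

Thus one asymptotic holds from primes down to conductors whose prime factors have norm $(\log|D|)^{O(1)}$. In the second application the field does not depend on $k$.

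\begin{thm}\label{thm:absolute}
There are absolute constants $q_0$ and $\delta_0>0$ such that the following holds for every odd $q\ge q_0$ and every $k\ge1$. If $g\to\infty$ and $m/2g\to c$ with $0<c<\frac12+\delta_0$, then
\[
\frac1{\#\cP_{2g+1}}\sum_{P\in\cP_{2g+1}}M(m;d_k\chi_P)^2\sim a_{2k}\,q^mI_k(m;g).
\]
\end{thm}

By the functional equation the same holds for $k-\frac12-\delta_0<c<k$. We have not computed $q_0$ or $\delta_0$. We do not reach the whole range of $c$ with $q$ independent of $k$, and we prove nothing for small $q$ or over the integers.

Theorem \ref{thm:bilinear} rests on a vanishing theorem for braid groups of a punctured plane, with coefficients in several hyperelliptic local systems at once. Its range is independent of the number of punctures. The case of one local system and no punctures follows from \cite{BDPW,MPPRW}. Our proof does not use the cohomology of arithmetic groups. It combines the module-theoretic approach to stability of \cite{EVW,RW1} with local cohomology on a Lagrangian Grassmannian. For stable homology as a localization see \cite{RW2}, and for the extrapolation of a vanishing line from low degrees see \cite{ES,Ma}.

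Section \ref{sec:prelim} recalls standard facts, and Section \ref{sec:vanishing} proves the vanishing theorem. Theorems \ref{thm:bilinear} and \ref{thm:types} are proved in Section \ref{sec:bilinear}, and the variances are computed in Section \ref{sec:divisor}.

\section{Preliminaries on $L$-functions and symplectic characters}\label{sec:prelim}

For a Dirichlet character $\psi$ put $\cL(u,\psi)=\sum_f\psi(f)u^{\deg f}$. All sums over polynomials are over monic ones. If $D$ is square-free and nonconstant, then
\begin{equation}\label{eq:L}
\cL(u,\chi_D)=(1-u)^{\epsilon}\det(1-u\sqrt q\,\Theta_D),
\end{equation}
where $\epsilon$ is $1$ or $0$ according as $\deg D$ is even or odd.

Let $\V$ be a complex symplectic space of dimension $2g$. The representation $V_\lambda=V_\lambda(\V)$ with character $\spc_\lambda$ is the traceless part of the Schur functor $S_\lambda(\V)$. Put
\[
\cF^{k,l}(E)=\textstyle\bigwedge(E\otimes\C^k)\otimes\Sym(E\otimes\C^l).
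\]
If $\lambda$ has rank at most $r$, then $S_\lambda$ is a direct summand of $\cF^{r,r}$ by Pieri's rules. In particular
\begin{equation}\label{eq:dim}
\dim V_\lambda\le2^{4gr+|\lambda|}.
\end{equation}
We use two consequences of the symplectic Pieri and branching rules:
\begin{itemize}
\item[(P)] each $V_\nu$ in $V_\kappa\otimes\Sym^e(\V\otimes\C^l)$ has $\ell(\nu)\ge\ell(\kappa)-l$ and $|\nu|\le|\kappa|+e$;
\item[(B)] each $V_\nu$ in the restriction of $V_\kappa$ to $\Sp(2g-2)$ has $\ell(\nu)\ge\ell(\kappa)-2$ and $|\nu|\le|\kappa|$.
\end{itemize}

Skew Howe duality \cite{Ho} gives an action of $\Sp_{2k}(\C)$ on $\bigwedge(\V\otimes\C^k)$ that commutes with $\Sp(\V)$ and is compatible with orthogonal direct sums in $\V$. The space of weight $(g-n_1,\dots,g-n_k)$ is $\bigotimes_i\bigwedge^{n_i}\V$, and
\begin{equation}\label{eq:howe}
\textstyle\bigwedge(\V\otimes\C^k)=\bigoplus_{\kappa_1\le k,\ \ell(\kappa)\le g}V_\kappa\otimes N_\kappa(g).
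\end{equation}
Here $N_\kappa(g)$ is irreducible of highest weight $(g-\kappa'_k,\dots,g-\kappa'_1)$, and $\kappa'$ is the conjugate partition. Put $\Delta(x)=\prod_{i<j}(x_i-x_j)$, $\Omega(x)=\prod_{i\le j}(1-x_ix_j)$ and $\rho=(k-1,\dots,0)$. From \eqref{eq:howe} and Weyl's character formula (compare \cite{BG}), for $\lambda_1\le k$ and $\ell(\lambda)\le g$,
\begin{equation}\label{eq:coef}
\spc_\lambda(U)=(-1)^{|\lambda|}\,[x^{\lambda'+\rho}]\ \Delta(x)\Omega(x)\prod_{i=1}^k\det(1-x_iU).
\end{equation}

Let $Y$ be the Lagrangian Grassmannian of $\C^{2k}$, with tautological subbundle $\mathcal S$, and let $\mathcal E_\kappa=S_{\kappa'}(\mathcal S)$. By the Borel--Weil--Bott theorem,
\begin{equation}\label{eq:bwb}
H^0(Y,\mathcal E_\kappa(g))=N_\kappa(g),\qquad H^{i}(Y,\mathcal E_\kappa(g))=0\quad(i>0)
\end{equation}
for $g\ge\ell(\kappa)$, while $H^0=0$ for smaller $g$. So $\mathcal N_\kappa=\bigoplus_gN_\kappa(g)$ is a finitely generated torsion-free module of rank $s_{\kappa'}(1^k)$ over the domain $\mathcal N_\varnothing$. Multiplication is the Cartan product.

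\section{A vanishing result}\label{sec:vanishing}

Let $B_1,\dots,B_t\in\C[x]$ be distinct monic square-free polynomials whose degrees $s_1,\dots,s_t$ have the same parity. Let $S$ be a set of $s$ points containing their roots, and put $U=\C\setminus S$. We view the configuration space $\Conf_m(U)$ as a space of monic polynomials $A$, and write $\PConf_m(U)$ for its ordered version. Let $\V_j$ be the local system given by $H^1$ of the smooth projective curve $y^2=A(x)B_j(x)$. For partitions $\lambda^1,\dots,\lambda^t$ put
\[
\mathbb W=\textstyle\bigotimes_jV_{\lambda^j}(\V_j),\qquad |\boldsymbol\lambda|=\sum_j|\lambda^j| .
\]

\begin{thm}\label{thm:vanishing}
There is a constant $K=K(r,t)$ with the following property. Suppose that each $\lambda^j$ has rank at most $r$, and that $m+s_1$ is odd or $|\boldsymbol\lambda|$ is even. Then
\[
H_d(\Conf_m(U),\mathbb W)=0\qquad\text{if}\quad 8d<|\boldsymbol\lambda|\quad\text{and}\quad m\ge K(d+1).
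\]
\end{thm}

It suffices to treat odd $m+s_1$. In the even case, pass to the finite cover on which one root $z$ of $A$ is marked, and fibre it over $z\in U$. By transfer and the Leray--Serre spectral sequence, it is enough to prove vanishing on a fibre. The coordinate $1/(x-z)$ identifies the fibre with an instance of the odd case having $m-1$ moving points. Each $\V_j$ is twisted by the same quadratic character, that of $\sqrt{A'(z)}$, and the twist disappears from $\mathbb W$ because $|\boldsymbol\lambda|$ is even.

\subsection{Vanishing for very many points}

\begin{lem}\label{lem:stable}
Fix $S$, the $B_j$, arbitrary partitions $\lambda^j$, and $d$ with $8d<|\boldsymbol\lambda|$. Then $H_d(\Conf_m(U),\mathbb W)=0$ for all sufficiently large $m$ with $m+s_1$ odd.
\end{lem}

\begin{proof}
Let $L_1,\dots,L_p$ be rank one local systems on a punctured plane $U'$. Consider the Leray spectral sequence of $\PConf_p(U')\subset (U')^p$ with coefficients in $\boxtimes L_j$ \cite{To}. A partition of $\{1,\dots,p\}$ into $p-i$ blocks $J$ contributes $\prod_J(|J|-1)!$ copies of $H^a((U')^{p-i},\boxtimes_J\bigotimes_{j\in J}L_j)$ in degree $a+i$. At most $2i$ indices lie outside singleton blocks. Therefore:
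\begin{itemize}
\item[$(*)$] $H_e(\PConf_p(U'),\boxtimes L_j)$ has dimension $O_{e,U'}(p^{2e})$, and it vanishes if more than $2e$ of the $L_j$ are nontrivial.
\end{itemize}

Choose $u_j=m/(4t)+O(1)$ with $u_j\equiv|\lambda^j|\pmod 2$. Put $u=\sum u_j$ and $\Gamma=\prod_j(u_j/\mathrm e)^{u_j/2}$. We will use that $\binom{u_j}{w}(u_j-w-1)!!\asymp m^{w/2}(u_j/\mathrm e)^{u_j/2}$ for fixed $w\equiv u_j\pmod2$. By Brauer's decomposition of tensor powers, $\mathbb W$ has multiplicity $\gg m^{|\boldsymbol\lambda|/2}\Gamma$ in $\bigotimes_j\V_j^{\otimes u_j}$. So it suffices to prove
\begin{equation}\label{eq:count}
\dim H_d\bigl(\Conf_m(U),\textstyle\bigotimes_j\V_j^{\otimes u_j}\bigr)\ll m^{4d}\,\Gamma .
\end{equation}

The fibre of $\V_j$ is $H^1_c$ of $\C$ with coefficients in the Kummer sheaf of $\sqrt{AB_j}$, extended by zero at the roots, and the other $H^i_c$ vanish. Introduce $u$ points $x_i\in\C$, of which $u_j$ have colour $j$. By duality and the K\"unneth formula, the group in \eqref{eq:count} is a summand of $H_c^{2m+u-d}(\PConf_m(U)\times\C^u)$ with coefficients in the product of these Kummer sheaves.

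Stratify the support according to the coincidences of the $x_i$ with each other and with $S$. Call a block of coinciding points \emph{free} if it lies outside $S$. A stratum with $b$ free blocks is a copy of $\PConf_{m+b}(U)$, and it contributes its homology in degree $e=d-(u-2b)\le d+u<m/2$.

Suppose that some block has odd size. On each fibre of the projection to the $x_i$, every root of $A$ then carries a nontrivial local system. By $(*)$ the stratum contributes nothing.

Suppose that all blocks have even size. Then $\prod_iA(x_i)$ is a square, so the local system is an external product, and a free pair with two different colours carries a nontrivial factor. If the stratum contributes, $(*)$ shows that there are at most $2e$ such pairs. The blocks other than free pairs contain at most $2(u-2b)$ points in total. Hence all but at most $4e+2(u-2b)\le4d$ of the points lie in free pairs of one colour. There are $O(m^{2d}\Gamma)$ such strata, and each contributes $O(m^{2d})$.
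\end{proof}

\subsection{An algebra and a module}

Give $E_n=\C^n$ the alternating form $\langle e_i,e_j\rangle=\operatorname{sgn}(j-i)$ and the functional $\phi(e_i)=1$. The $i$th generator of the braid group $\Br_n$ acts by the transvection $x\mapsto x+\langle x,w_i\rangle w_i$, where $w_i=e_i-e_{i+1}$. This is the Burau representation at $-1$. It fixes $\phi$ and $v_n=e_1-e_2+\dots\pm e_n$.

For odd $n$, the vector $v_n$ spans the radical, and $E_n=\V(n)\oplus\C v_n$ with $\V(n)=\ker\phi$. By the Picard--Lefschetz formula, $\V(n)$ is the monodromy representation of the curves $y^2=D(x)$ \cite{AC}. For even $n$ the form is nondegenerate and $\langle x,v_n\rangle=-\phi(x)$; we put $\V(n)=E_n$. The logarithms of the transvections generate the Lie algebra $\Sym^2(\ker\phi)$. So in both cases the Zariski closure of $\Br_n$ is the whole group preserving the form and $\phi$.

Let $C_*$ denote the bar complex computing group homology. Juxtaposition of braids, the identification $E_m\oplus E_{m'}=E_{m+m'}$ and the shuffle product make
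\[
\bR^{k,l}=\bigoplus_{m\ge0}C_*(\Br_m,\cF^{k,l}(E_m))
\]
an augmented differential graded algebra. We call $m$ the \emph{level}, and call a module \emph{bounded} if it vanishes in all large levels. Put $\bR=\bR^{rt,rt}$.

The group $\Pi_m=\pi_1\Conf_m(U)$ is a subgroup of $\Br_{s+m}$. Forgetting the fixed strands that are not roots of $B_j$ maps it to $\Br_{s_j+m}$. Juxtaposition makes
\[
\bM=\bigoplus_{m\ge0}C_*\bigl(\Pi_m,\textstyle\bigotimes_j\cF^{r,r}(E_{s_j+m})\bigr)
\]
a right $\bR$-module. Tensor products of differential graded modules are derived, and are taken over the algebra under discussion. The next lemma is well known for the algebra \cite{ETW,RW1}. For the module we use a compression argument in the style of Bigelow \cite{Bi}.

\begin{lem}\label{lem:cells}
In level $m$, the homology of $\bM\otimes\C$ is concentrated in degree $m$. The same holds for $\C\otimes\C$ over any $\bR^{k,l}$.
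\end{lem}

\begin{proof}
Place the punctures in $\Re z<0$, at distinct heights. For $1\le i\le m$ let $O_i\subset X=\Conf_m(U)$ be the open set where $i$ of the points have real parts that are positive and larger than those of all the other points. The intersections of the $O_i$ are classifying spaces of the groups $\Pi_{m_0}\times\Br_{m_1}\times\dots\times\Br_{m_j}$ in the bar construction of $\bM\otimes\C$, compatibly with inclusions. By Mayer--Vietoris and duality, the level $m$ part of $H_d(\bM\otimes\C)$ is
\[
H_d\bigl(X,\textstyle\bigcup O_i\bigr)=H_c^{2m-d}(Z),\qquad Z=\Conf_m(\{\Re z\le0\}\setminus S),
\]
with local coefficients.

Draw a horizontal ray to the left from each puncture, and stratify $Z$ by the number of points on each ray. The complement of the rays is homeomorphic to a closed half-plane. A configuration space of at least one point in a closed half-plane has a factor $(-\infty,0]$, given by translation. So it has no compactly supported cohomology with any local coefficients. The remaining strata have all their points on the rays, and are open cells of dimension $m$.

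For $\C\otimes\C$, use $X=\Conf_m(\C)$ and $1\le i<m$, and drop the positivity condition. Then $Z\cong\mathbb R^{m+1}$ consists of the configurations on one vertical line, and the group in degree $d$ is $H_c^{2m-d+1}(Z)$.
\end{proof}

We have $\V(n+2)=\V(n)\perp H$. The plane $H$ is spanned by $w=w_{n+1}$ and $h$, where $h=e_{n+1}-v_{n+2}$ for odd $n$ and $h=e_{n+1}+v_n$ for even $n$. Identify $E_2$ with $H$ by $w_1\mapsto w$ and $e_1\mapsto h$. For odd $n$, identify $v_n$ with $v_{n+2}$.

\begin{lem}\label{lem:central}
Let $y\in\bigwedge(E_2\otimes\C^k)$ be invariant under $\mathrm{SL}(E_2)$. Then its class in level $2$ of $H_0(\bR^{k,l})$ is central in $H_*(\bR^{k,l})$. Its action on $H_*(\bR^{k,l})$, and on $H_*(\bM)$ when $k=l=rt$, is induced by $x\mapsto xy$ with $y$ regarded as an element of $\bigwedge(H\otimes\C^k)$.
\end{lem}

\begin{proof}
Give $w_1$ weight $1$ and $e_1$ weight $-1$, so that $y$ has weight $0$. The generator of $\Br_2$ is the exponential of a raising operator of $\mathfrak{sl}_2$. Hence vectors of positive weight in $\cF^{k,l}(E_2)$ vanish in the $\Br_2$-coinvariants.

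The braid carrying the first two of $m+2$ strands to the end conjugates $1\times\Br_m$ to $\Br_m\times1$. It sends $e_1,e_2$ to $e_{m+1},e_{m+2}$, and $e_{j+2}$ to $e_j-2w_{m+1}$. So it sends $yx$ to $xy$ plus terms of positive weight in the last two strands. These terms induce zero on homology, since the map to $H_*(\Br_{m+2})$ factors through $H_*(\Br_m\times\Br_2)$. This proves centrality.

Juxtaposition sends $e_1\in E_2$ to $h$ plus a vector orthogonal to $H$, and for odd $n$ it sends $v_n$ to $v_{n+2}+w$. So the two products in the second assertion differ by terms of positive weight in $H$. The half twist of the two new strands acts only on $H$, and the old braid group acts only on $H^\perp$. These terms therefore also induce zero.
\end{proof}

Write $y_\varnothing$ for the class of $y=1$. The next proof is the one-variable argument of \cite{EVW,RW1}.

\begin{lem}\label{lem:sym}
For fixed $d$ and $l$, multiplication by $y_\varnothing$ on $H_d(\bR^{0,l})$ is bijective in all large levels.
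\end{lem}

\begin{proof}
Let $R_0=H_0(\bR^{0,l})$. In level $m$ it is the graded dual of the space of $\Br_m$-invariant polynomials on $E_m^l$. For $m\ge2l+4$, Witt's theorem shows that the Zariski closure of $\Br_m$ moves a general $l$-tuple into $E_{m-2}^l$. So restriction of invariants to $E_{m-2}^l$ is injective, and $R_0/y_\varnothing$ is bounded.

Let $\bX$ be the cone of left multiplication by $y_\varnothing$ on $\bR^{0,l}$. It is a right module, its homology is killed by $y_\varnothing^2$, and $\bX\otimes\C$ is bounded. Suppose that $H_e(\bX)$ is bounded for $e<d$. Then $\tau_{<d}\bX$ has a finite filtration by sums of shifts of $\C$. By Lemma \ref{lem:cells}, each homology group of $\tau_{<d}\bX\otimes\C$ is bounded. Hence so is $H_d(\tau_{\ge d}\bX\otimes\C)$, which is the space of generators of $H_d(\bX)$ over $R_0$. Since $R_0/y_\varnothing^2$ is bounded, $H_d(\bX)$ is bounded. The lemma follows by induction.
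\end{proof}

\subsection{Local cohomology}

For $I\subset\{1,\dots,rt\}$ let $y_I\in\bigwedge(E_2\otimes\C^{rt})$ be the product of the area forms of the copies of $E_2$ indexed by $I$. There are $J=2^{rt}$ of these central classes. Write $H^i_\fa$ for local cohomology with respect to them, that is, the cohomology of the stable Koszul complex on the $y_I$. Put $L_d=8d+rt+2$.

\begin{lem}\label{lem:local}
Let $\sH$ be $H_d(\bR)$, or the part of $H_d(\bM)$ in the levels $m$ with $m+s_1$ odd.
\begin{enumerate}
\item An element killed by a power of $y_\varnothing$ lies in $H^0_\fa(\sH)$.
\item For $i\ge2$, $H^i_\fa(\sH)$ vanishes in levels $m>2L_d$.
\item $H^1_\fa(H_d(\bR))$ and $H^0_\fa(H_0(\bR))$ are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
We first take $\sH$ to be the part of $H_d(\bR)$ in the levels of one parity. Put $k=rt$, $G=\Sp_{2k}(\C)$ and $2g=\dim\V(m)$. By \eqref{eq:howe},
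\[
\sH_m=\bigoplus_\kappa N_\kappa(g)\otimes X_{\kappa,m},\qquad X_{\kappa,m}=H_d\bigl(\Br_m,V_\kappa\otimes\Sym(\V(m)\otimes\C^k)\bigr).
\]
For odd $m$ we omit the constant factor $\cF^{k,k}(\C v_m)$, on which everything acts trivially. By Lemma \ref{lem:central}, $\sH$ is a $G$-equivariant module over $\Sym W$, where $W=N_\varnothing(1)$. The $y_I$ are the extremal weight vectors of $W$, and $y_\varnothing$ is the highest one. Thus $y_\varnothing$ acts on highest weight vectors, giving maps $X_{\kappa,m}\to X_{\kappa,m+2}$. Let $X_{\kappa,\infty}$ be their direct limit, and $\overline X_{\kappa,m}$ the image of $X_{\kappa,m}$ in it.

If $y_\varnothing^jx=0$ and $\xi\in\operatorname{Lie}G$, then $y_\varnothing^{j+1}\xi x=0$ by the Leibniz rule. So the $y_\varnothing$-power torsion is $G$-stable. As the $y_I$ are conjugate up to sign, this proves (1). It also shows that
\[
\overline\sH:=\sH/H^0_\fa(\sH)=\bigoplus_{\kappa,m}N_\kappa(g)\otimes\overline X_{\kappa,m}.
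\]

We claim that $X_{\kappa,\infty}=0$ if $\ell(\kappa)>L_d$. Multiplication by $y_\varnothing$ preserves the symmetric degree, so we may fix that degree. For odd $m$, (P) shows that the coefficients involve only finitely many $V_\nu$, all with $|\nu|>8d$, and Lemma \ref{lem:stable} applies. For even $m$, the map $X_{\kappa,m-2}\to X_{\kappa,m}$ factors through the homology of $\Br_{m-1}$, and the same argument applies by (P) and (B).

Only finitely many $\kappa$ therefore occur in $\overline\sH$. In $W\otimes N_\kappa(g)$ the Cartan component $N_\kappa(g+1)$ occurs once, and all other highest weights are lower. Hence $\overline\sH$ has a finite filtration by submodules, with quotients $Q_\kappa=\bigoplus_mN_\kappa(g)\otimes\overline X_{\kappa,m}$ on which $W$ acts by the Cartan product. There are exact sequences
\[
0\to Q_\kappa\to\mathcal N_\kappa\otimes X_{\kappa,\infty}\to\bigoplus_mN_\kappa(g)\otimes(X_{\kappa,\infty}/\overline X_{\kappa,m})\to0,
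\]
whose last terms are $\fa$-torsion. The $y_I$ have no common zero on $Y$, because their zero locus is closed, torus-stable and without fixed points. So $H^0_\fa(\mathcal N_\kappa)=H^1_\fa(\mathcal N_\kappa)=0$, and $H^i_\fa(\mathcal N_\kappa)=\bigoplus_gH^{i-1}(Y,\mathcal E_\kappa(g))$ for $i\ge2$. Now (2) follows from \eqref{eq:bwb}. Moreover, $H^1_\fa(Q_\kappa)$ is the last term of the sequence.

For fixed $\kappa$, the map $X_{\kappa,m}\to X_{\kappa,m+2}$ is bijective for large $m$. Indeed, $X_{\kappa,m}$ is the kernel of the raising operators between weight spaces of the form
\[
H_d\bigl(\Br_m,\textstyle\bigotimes_i\bigwedge^{n_i}\V(m)\otimes\Sym(\V(m)\otimes\C^k)\bigr),\qquad\sum n_i\le|\kappa|,
\]
and these operators commute with $y_\varnothing$. Each such space is a direct summand of the level $m$ part of $H_d(\bR^{0,k+|\kappa|})$, compatibly with $y_\varnothing$, so Lemma \ref{lem:sym} applies. Hence $H^1_\fa(\sH)$ is bounded. When $d=0$, Zariski density together with (P) and (B) gives $X_{\kappa,m}=0$ for all $m$ if $\ell(\kappa)>L_0$. So $H^0_\fa(\sH)$ is then bounded too, proving (3).

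For $\bM$, apply \eqref{eq:howe} to each $\V_j$ with $k=r$. Now $G=\Sp_{2r}(\C)^t$, $W=N_\varnothing(1)^{\otimes t}$, $\kappa$ is a $t$-tuple of partitions, and $Y$ is replaced by $Y^t$. The extremal vectors are the same $y_I$. By (P) and Lemma \ref{lem:stable}, $X_{\kappa,\infty}=0$ if any entry of $\kappa$ has length greater than $L_d$. The proofs of (1) and (2) are unchanged.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vanishing}}

Since $y_I$ is central in homology, there is a derived localization $\bR\to\bR[y_I^{-1}]$, a map of differential graded algebras that induces the ordinary localization on homology \cite{BCL}. Let $\bG$ be the tensor product, in any order, of the fibres of these $J$ maps. It is a bimodule. For each right module $\bX$ there is a spectral sequence of $H_*(\bR)$-modules
\begin{equation}\label{eq:ss}
E_2=H^i_\fa(H_e(\bX))\ \Longrightarrow\ H_{e-i}(\bX\otimes\bG),\qquad0\le i\le J.
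\end{equation}
Put $\bN=\bM\otimes\bG$. Its homology is $\fa$-torsion and vanishes in degrees below $-J$. Since localization kills torsion modules,
\[
\bN\otimes\bG\simeq\bN,\qquad\C\otimes\bG\simeq\C,\qquad\bN\otimes\C\simeq\bM\otimes\C .
\]

Truncate $\bG$ as a left module, putting $\bG'=\tau_{\ge1}\bG$ and $\bT=\tau_{\le0}\bG$. By Lemma \ref{lem:local} and \eqref{eq:ss} for $\bX=\bR$, the homology of $\bT$ lies in degrees $[-J,0]$ and in levels at most some $c_0=c_0(r,t)\ge0$. Put $K_1=J+c_0+2$.

A bounded $H_0(\bR)$-module has an exhaustive increasing filtration, starting from its top level, whose quotients are sums of shifts of $\C$. Applying this to the homology of $\bT$ and using Lemma \ref{lem:cells}, we see that $H_d(\bN\otimes\bT)$ and $H_d(\C\otimes\bT)$ vanish in levels above $d+J+c_0$. The triangle $\C\otimes\bG'\to\C\to\C\otimes\bT$ then shows that $H_d(\C\otimes\bG')$ is nonzero only for $d\ge1$ and in levels at most $K_1d$.

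We claim that
\begin{equation}\label{eq:line}
H_d(\bN)\text{ vanishes in levels }m>K_1(d+J+1).
\end{equation}
Use induction on $d\ge-J$ and the triangle $\bN\otimes\bG'\to\bN\to\bN\otimes\bT$. The last term satisfies the bound. The group $H_d(\bN\otimes\bG')$ depends only on $\tau_{<d}\bN$, whose homology is bounded by induction and can be filtered as above. Its levels are therefore at most $K_1(d'+J+1)+K_1(d-d')$ for some $d'<d$. This proves \eqref{eq:line}.

Now let $x\in H_d(\Conf_m(U),\mathbb W)$, with $m+s_1$ odd and $8d<|\boldsymbol\lambda|$. The summands $V_\lambda\subset S_\lambda\subset\cF^{r,r}$ embed this group in $H_d(\bM)$. Traceless tensors stay traceless in a larger symplectic space. So by Lemmas \ref{lem:central} and \ref{lem:stable}, a power of $y_\varnothing$ kills $x$, and $x\in H^0_\fa(H_d(\bM))$ by Lemma \ref{lem:local}(1). The differentials of \eqref{eq:ss} send $x$ to subquotients of $H^i_\fa(H_{d+i-1}(\bM))$ with $2\le i\le J$. These vanish in level $m$ if $m>2L_{d+J}$. In that case $x$ lifts to $H_d(\bN)$, so $x=0$ if also $m>K_1(d+J+1)$. Both conditions follow from $m\ge K(d+1)$ for a suitable $K(r,t)$. \qed

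\section{Bilinear sums and factorization types}\label{sec:bilinear}

\begin{prop}\label{prop:corr}
Let $t\in\{1,2\}$, let $B_1,\dots,B_t\in\mathcal M_b$ be distinct, and let $n=a+b$. If $t=1$, assume that $n$ is odd. There are $C,\theta_1>0$ depending only on $r$ such that, for $\lambda$ of rank at most $r$,
\[
\Bigl|\sum_{A\in\mathcal M_a}\prod_{j=1}^t\spc_\lambda(\Theta_{AB_j})\Bigr|\le C^{\,n+|\lambda|}\,q^{a+1-\theta_1\min(a,|\lambda|)} .
\]
\end{prop}

\begin{proof}
We may assume that the $B_j$ are square-free. Let $U\subset\mathbb A^1$ be the complement of their $s\le2b$ roots. The summand is the trace function of a lisse sheaf $\mathbb W$ on $\Conf_a(U)$, pure of weight $0$.

Lift the roots to the Witt vectors of $\overline\F_q$. The curves and the sheaf lift with them. The scheme $\PConf_a(U)$ is the complement of a relative normal crossings divisor in its Fulton--MacPherson compactification, taken relative to the punctures. The sheaf is tame by Abhyankar's lemma. So its compactly supported cohomology agrees with that of the complex fibre, as in \cite[Section 7]{EVW}, and the same holds for $\Conf_a(U)$ on taking invariants. By Theorem \ref{thm:vanishing} and duality, $H_c^{2a-d}(\Conf_a(U),\mathbb W)=0$ for $d<\min(|\lambda|/8,\,a/K-1)$.

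Over $\C$, order the $a+s$ moving points and punctures lexicographically. Record whether each is a puncture, and whether it has the same real part as its predecessor. This divides $\Conf_a(U)$ into at most $4^{a+s}$ open cells, so the Betti numbers sum to at most $4^{a+s}(\dim V_\lambda)^t$. The result follows from \eqref{eq:dim}, the trace formula and Deligne's bound \cite{De}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
By Cauchy--Schwarz, the square of the left side is at most
\[
\|\alpha\|_2^2\sum_{B_1,B_2}|\beta_{B_1}\beta_{B_2}|\,\Bigl|\sum_A\spc_\lambda(\Theta_{AB_1})\,\spc_\lambda(\Theta_{AB_2})\Bigr| .
\]
The terms $B_1=B_2$ contribute at most $q^a(\dim V_\lambda)^2\|\beta\|_2^2$ to the sum. For the others, use Proposition \ref{prop:corr} and $\|\beta\|_1^2\le q^b\|\beta\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:types}]
It suffices to prove the bound $C^nq^{n+1-2\delta n}$ with $C,\delta>0$ depending only on $r$.

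If all parts of $\sigma$ are at most $2n/3$, split $\sigma$ into two partitions $\sigma_1,\sigma_2$, each of size at least $n/3$. The number of factorizations $D=AB$ with $A\in\cP_{\sigma_1}$ and $B\in\cP_{\sigma_2}$ is the same positive integer for all $D\in\cP_\sigma$. Apply Theorem \ref{thm:bilinear} to the indicator functions of $\cP_{\sigma_1}$ and $\cP_{\sigma_2}$.

Otherwise write $D=fE$ with $f$ prime of degree greater than $2n/3$, and fix $E$. Since only square-free $f$ contribute, we may detect primes by $\Lambda(f)$. Vaughan's identity, with subscripts comparing degrees to $n/5$, reads
\[
\Lambda_>=\mu_\le*\deg-\mu_\le*\Lambda_\le*1+(\mu_>*1)*\Lambda_> .
\]
The first two terms have a free variable of degree greater than $n/5$. We sum over it by Proposition \ref{prop:corr} with $t=1$. The third term is bilinear, with both degrees greater than $n/5$ and coefficients at most $2^n$, so Theorem \ref{thm:bilinear} applies. The remaining variables are summed trivially.
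\end{proof}

\section{Symplectic variances of the divisor function}\label{sec:divisor}

From now on $n=2g+1$. Implied constants and $o(n)$ terms may depend on $q$ and $k$, while $C$ denotes absolute constants.

\subsection{The matrix integral}

Let $h_\lambda(g;m,m')$ be the multiplicity of $V_\lambda$ in $\bigwedge^m(\V\otimes\C^k)\otimes\bigwedge^{m'}(\V\otimes\C^k)$. By \eqref{eq:L},
\begin{equation}\label{eq:expand}
q^{-m}M(m;d_k\chi_D)^2=\sum_\lambda h_\lambda(g;m,m)\,\spc_\lambda(\Theta_D),\qquad h_\varnothing(g;m,m)=I_k(m;g).
\end{equation}
Here $\lambda_1\le2k$, and $|\lambda|$ is even and at most $2m$. By \eqref{eq:howe} with $2k$ in place of $k$, the function $h_\lambda$ is the Hilbert function of $\mathcal N_\lambda$ for a grading by $\mathbb Z^3$. In particular the coefficients in \eqref{eq:expand} sum to $g^{O(1)}$.

\begin{lem}\label{lem:ratio}
Let $m/2g\to c\in(0,k)$. Then $h_\lambda(g;m,m)/I_k(m;g)$ tends to $s_{\lambda'}(1^{2k})$ for each fixed $\lambda$ of even size. For large $g$ it is $O_c(s_{\lambda'}(1^{4k}))$, uniformly in $\lambda$.
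\end{lem}

\begin{proof}
The domain $\mathcal N_\varnothing$ has nonzero elements in the degrees $(1;2i,2i')$ for $0\le i,i'\le k$, and in degree $(1;1,1)$. So it is nonzero in every degree $u$ of the lattice $m\equiv m'\pmod2$ that lies far enough inside the cone $0<m,m'<2kg$. For such $u$ we have $h_\varnothing(v+u)\ge h_\varnothing(v)$, and we say that $v+u$ lies above $v$.

Let $v_0$ be such a degree. The function $h_\varnothing(jv_0)$ is nondecreasing and eventually quasi-polynomial. So it is asymptotic to a positive multiple of $j^e$, for some $e\le\dim\mathcal N_\varnothing$. Given $\varepsilon>0$, choose the direction of $v_0$ close to $(1;2c,2c)$. For large $g$, the point $v=(g;m,m)$ and any fixed lattice translate of it lie between $jv_0$ and $j'v_0$, with $j'/j\le1+\varepsilon$. Hence a fixed translation changes $h_\varnothing(v)$ by a factor $1+o(1)$. Also, every degree of $N_\varnothing(g)$ lies below some $j''v_0$ with $j''\ll j$. So $h_\varnothing(g;\cdot,\cdot)\ll h_\varnothing(v)$.

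The module $\mathcal N_\lambda$ contains, and is contained in, graded free modules of rank $s_{\lambda'}(1^{2k})$ with degrees in the lattice. This gives the limit. The inclusion of $\mathcal S$ in the trivial bundle gives $N_\lambda(g)\subset S_{\lambda'}(\C^{4k})\otimes N_\varnothing(g)$, and hence the bound.
\end{proof}

\subsection{Averages over a factorization type}

Let $\lambda_1\le k$; for the variance we will replace $k$ by $2k$. By \eqref{eq:L} and \eqref{eq:coef},
\begin{equation}\label{eq:dirichlet}
\spc_\lambda(\Theta_D)=(-1)^{|\lambda|}[x^{\lambda'+\rho}]\ \Delta(x)\Omega(x)\sum_{f_1,\dots,f_k}\chi_D(F)\prod_i(x_i/\sqrt q)^{\deg f_i},
\end{equation}
where $F=f_1\cdots f_k$. Put $x_{P,i}=(x_i/\sqrt q)^{\deg P}$ and
\[
Z_P=\frac12\sum_\pm\prod_i(1\pm x_{P,i})^{-1},\qquad\mathcal A(x)=\prod_P\Omega(x_P)Z_P=\sum_\lambda a(\lambda)s_{\lambda'}(x).
\]
The factors of $\mathcal A$ are $1+O(\max_i|x_{P,i}|^4)$, so the product converges for $|x_i|\le q^{1/5}$. Thus $a(\lambda)\ll q^{-|\lambda|/5}$. Also $a(\lambda)=0$ for odd $|\lambda|$, and $\mathcal A(1^k)=a_k$.

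Since $\prod_P\Omega(x_P)=\Omega(x)$, the terms of \eqref{eq:dirichlet} with $F$ a square have generating function $\Delta\mathcal A\prod_{P\mid D}Z_P^{-1}$. If all prime factors of $D$ have degree at least $4\log_qn$, the last product is $1+O(1/n)$ for $|x_i|\le q^{1/5}$. We will show, with $\eta>0$, that
\begin{equation}\label{eq:mean}
\langle\spc_\lambda(\Theta_D)\rangle_\sigma=a(\lambda)+O\bigl(q^{-|\lambda|/5}/n+q^{-\eta n}\bigr).
\end{equation}
For this it suffices that the non-square terms average to $O(q^{-\eta n})$.

If \eqref{eq:mean} holds for all $\lambda$ in \eqref{eq:expand}, then Lemma \ref{lem:ratio} and dominated convergence give
\begin{equation}\label{eq:conclude}
\frac{\langle M(m;d_k\chi_D)^2\rangle_\sigma}{q^mI_k(m;g)}\longrightarrow\sum_\lambda a(\lambda)s_{\lambda'}(1^{2k})=a_{2k}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:var}]
If $\sigma$ has $m_d$ parts equal to $d$, then
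\[
\#\cP_\sigma=\prod_d\binom{\#\cP_d}{m_d}\ge\prod_d\Bigl(\frac{q^d}{2n}\Bigr)^{m_d}\ge q^{(1-2/C_1)n}.
\]
So for large $C_1$, Theorem \ref{thm:types} with $r=2k$ gives \eqref{eq:mean} when $|\lambda|>n/2$.

Let $|\lambda|\le n/2$, and let $F$ be a non-square occurring in \eqref{eq:dirichlet}, so that $\deg F\le n/2$. By the Riemann hypothesis, $\sum_{P\in\cP_d}\left(\frac PF\right)\ll nq^{d/2}$. Hence the logarithm of
\[
\prod_d\prod_{P\in\cP_d}\Bigl(1+z_d\Bigl(\frac PF\Bigr)u^d\Bigr)
\]
is at most $Cn$ in absolute value for $|z_d|=1$ and $|u|=\frac12q^{-1/2}$. Extracting a coefficient gives $|\sum_{D\in\cP_\sigma}\chi_D(F)|\le C^nq^{n/2}$. The non-square terms therefore average to $O(C^nq^{3n/4+o(n)}/\#\cP_\sigma)$, which proves \eqref{eq:mean} for large $q$ and $C_1$. Now \eqref{eq:conclude} gives the variance.

For the moment, use $\det(1-U)^k=\sum_\lambda(-1)^{|\lambda|}\dim N_\lambda(g)\,\spc_\lambda(U)$. The ratio of $\dim N_\lambda(g)$ to $\dim N_\varnothing(g)$ tends to $s_{\lambda'}(1^k)$ and is at most $s_{\lambda'}(1^{2k})$, so the same argument applies.
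\end{proof}

\subsection{One field for all $k$}

We now apply Theorem \ref{thm:bilinear} to the curves $y^2=F(x)$. The divisor function becomes an arbitrary coefficient, and only $r=1$ is needed. Let $\theta$ be the constant for $r=1$, and put $\delta=\min(1/40,\theta/10)$. By \eqref{eq:conclude}, the following proposition implies Theorem \ref{thm:absolute} with $\delta_0=\delta/2$.

\begin{prop}
There is an absolute $q_0$ such that the following holds for odd $q\ge q_0$ and every $k$. If $\lambda_1\le k$, $\ell(\lambda)\le g$ and $|\lambda|\le(1+\delta)n$, then the non-square terms of \eqref{eq:dirichlet} average over $\cP_n$ to $O(q^{-\delta n/3})$.
\end{prop}

\begin{proof}
Put $N=|\lambda|$ and write $F=F_0E^2$ with $F_0\ne1$ square-free. We have $\deg E<n$, so $\left(\frac PF\right)=\left(\frac P{F_0}\right)$ for $P\in\cP_n$. Since $n$ is odd, reciprocity and the logarithmic derivative of \eqref{eq:L} give
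\[
\frac1{\#\cP_n}\sum_{P\in\cP_n}\chi_P(F)=\pm\frac{q^{n/2}}{n\,\#\cP_n}\Tr\Theta_{F_0}^n+O(q^{-2n/3}).
\]
The sign depends only on $N_0=\deg F_0$. The error contributes $O(q^{N/2-2n/3+o(n)})$, which is acceptable. After expanding $\Omega$ into monomials and fixing $N_0$, we must bound
\[
\Sigma=q^{-n/2}\,[x^{\mathbf m}]\ \Delta(x)\sum_{\substack{f_1,\dots,f_k\\ \deg F_0=N_0}}\Tr\Theta_{F_0}^n\prod_i(x_i/\sqrt q)^{\deg f_i},
\]
where $m_i=\lambda_i'+O(1)$. Only tuples with $\deg f_i\le n/2+O(1)$ and $\deg F=N+O(1)$ contribute. The trivial bound is $\Sigma\ll q^{(N_0-n)/2+o(n)}$. So we may assume that $N_0\ge(1-\delta)n$, and then $\deg E\le\delta n+O(1)$.

Multiplying Weyl's denominator by $\Tr U^n$ changes one exponent at a time. Hence $\Tr\Theta_{F_0}^n$ is a signed sum of at most $N_0$ characters $\spc_\nu(\Theta_{F_0})$, where $\nu$ is empty or a hook of size at most $n$. We treat each $\nu$ separately.

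\emph{Case $|\nu|\ge n/10$.} Fix the degrees of the $f_i$. By the constraints on these degrees, we can group the factors as $F=ff'$ with $\deg f,\deg f'\ge n/5$. Write $f=Gu^2A$ and $f'=Gu'^2B$, where $GA$ and $GB$ are square-free and $(A,B)=1$. Then $E=Guu'$ and $F_0=AB$, and $A$ and $B$ have degree at least $n/10$ for large $n$.

For fixed $G,u,u'$, the sum over $A$ and $B$ is a bilinear sum as in Theorem \ref{thm:bilinear}. Its coefficients are $O(q^{o(n)})$, by the divisor bound. So it is $O(C^nq^{N_0-\theta n/10+o(n)})$, where $C$ does not depend on $k$. There are at most $q^{(N-N_0)/2+o(n)}$ triples $G,u,u'$. The contribution to $\Sigma$ is
\[
\ll C^nq^{(N_0-n)/2-\theta n/10+o(n)}\ll C^nq^{-\delta n/2+o(n)} .
\]

\emph{Case $|\nu|<n/10$.} In terms of the complete and elementary symmetric functions of the eigenvalues, the hook $\nu=(a+1,1^b)$ has character $\sum_{j\in\mathbb Z}(-1)^jh_{a+1+j}\,e_{b-|j|}$ \cite{KT}. By \eqref{eq:L}, therefore,
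\[
\spc_\nu(\Theta_{F_0})=\sum_{\deg R\le|\nu|}c(R)\Bigl(\frac{F_0}R\Bigr),\qquad\sum_R|c(R)|\ll q^{n/20+o(n)},
\]
where $c(R)$ depends on $F_0$ only through $N_0$. Fix $R$ and put $\psi=\left(\frac\cdot R\right)$. Comparing Euler products,
\[
\sum_{f_1,\dots,f_k}z^{\deg F_0}\psi(F_0)\prod_i(x_i/\sqrt q)^{\deg f_i}=\mathcal G(x,z)\prod_i\cL(zx_i/\sqrt q,\psi),
\]
where $\mathcal G$ is holomorphic and $O(1)$ for $|z|\le1$ and $|x_i|\le q^{-1/100}$. We need the coefficient of $x^{\mathbf m}z^{N_0}$ after multiplication by $\Delta(x)$.

If $\psi$ is not principal, the Riemann hypothesis gives
\[
|\log\cL(u,\psi)|\le\sum_{j\ge1}\min(q^j,nq^{j/2})|u|^j=o(n)\qquad(|u|\le q^{-1/2-1/100}).
\]
By Cauchy's estimate the coefficient is $O(q^{n/50})$.

If $\psi$ is principal, then $\cL(u,\psi)=(1-qu)^{-1}\prod_{P\mid R}(1-u^{\deg P})$, and the product is $O(q^{o(n)})$. The Vandermonde factor leaves only one pole at a time:
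\[
\frac{\Delta(x)}{\prod_i(1-\sqrt q\,zx_i)}=\sum_i\pm\frac{x_i^{k-1}\Delta(x_1,\dots,\widehat{x_i},\dots,x_k)}{1-\sqrt q\,zx_i}.
\]
In the $i$th term, take $|x_i|=q^{-1/2-1/100}$ and $|x_j|=q^{-1/100}$ for $j\ne i$. As $m_i\le n/2+O(1)$, the coefficient is $O(q^{n/4+n/50})$.

The contribution of this case to $\Sigma$ is thus $O(q^{-n/2+n/20+n/4+n/50+o(n)})=O(q^{-n/6})$. Summing over $\nu$ and $N_0$ gives the bound $O(C^nq^{-\delta n/2+o(n)})$. The proposition follows once $q_0^{\delta/6}>C$.
\end{proof}

\end{document}
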